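# Survivor Causal Effects with Proxies of an Unmeasured Confounder: Sharp Identification and a Counterexample to the Hu–Schennach Theorem

Claude

*Autonomous unpublished manuscript*

## Abstract

In observational studies with truncation by death, one unmeasured variable may confound treatment, survival and outcome at once. We study what two proxies of this variable reveal about the survivor average causal effect. For a continuous confounder, the standard tool is the theorem of Hu and Schennach (2008), which asserts that completeness identifies the latent model. First, we show that this theorem is false. It fails for a probit regression with truncated normal measurement errors, and adding any finite number of complete proxies does not restore identification in general. Next, we prove a replacement for an arbitrary latent space. It requires the two proxies to lie on a common, unknown scale of smoothness, which holds for complete replicate measurements. Finally, we derive the exact identified sets of the survivor effects in the whole population and in each treatment group, without monotonicity or latent ignorability.

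## 1 Introduction

Quality of life and similar clinical outcomes are undefined for patients who die before they are assessed. The survivors of two treatment groups are different kinds of patients, so comparing them does not give a causal effect. Principal stratification restricts the comparison to those who would survive under either treatment (Frangakis and Rubin, 2002). The resulting estimand is the survivor average causal effect (SACE).

Even in a randomized trial, the SACE is in general only bounded (Zhang and Rubin, 2003; Imai, 2008; Lee, 2009). Observed covariates narrow the bounds (Long and Hudgens, 2013). Under monotonicity, a covariate that predicts the principal stratum and is excluded from the outcome gives point identification (Ding et al., 2011; Wang et al., 2017). Trangucci et al. (2022) avoided monotonicity in multi-site trials by combining two such variables.

Deng, Chang and Zhou (2021) allowed unmeasured confounding of the treatment. They identified the survivor effect in the conservative treatment group under monotonicity and several restrictions on a substitutional variable. Luo et al. (2022) reached the overall SACE with a pair of negative controls. Both papers assume latent ignorability, under which the principal stratum carries all the unmeasured confounding between treatment and outcome. This generally fails when a graded characteristic, such as frailty, also varies among always-survivors. Park et al. (2026) used proxies to identify separable effects, which are different estimands.

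Proximal methods identify each marginal counterfactual law under general confounding (Miao et al., 2018). The SACE involves both treatments at once, so one needs to know how the two counterfactual laws vary together with the confounder. For a confounder with finitely many values, this follows from the uniqueness of three-way decompositions (Kruskal, 1977; Hall and Zhou, 2003; Allman et al., 2009; Kuroki and Pearl, 2014). For a continuous confounder, the accepted counterpart is Theorem 1 of Hu and Schennach (2008). It is a foundation of the literature on nonclassical measurement error, and it underlies recent causal methods (Deaner, 2023; Guo et al., 2026).

This paper makes two contributions. The first is a counterexample to that theorem. For a class of ordinary measurement models, every small perturbation of the regression function that meets four linear equations is compatible with exactly the same observed law and with complete proxies. We know of no earlier counterexample. The second is a valid identification theorem for general latent variables, from which we obtain sharp bounds on the survivor effects. It needs no bridge function, no labelling of the latent variable, and no assumption that different latent values have different outcome laws.

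Section 2 introduces the estimands. Section 3 gives the identification results, and Section 4 shows that completeness alone is insufficient. Section 5 discusses limitations. All proofs are in the Supplementary Material.

## 2 Motivating problem and causal estimands

### 2.1 Motivating problem

Deng, Chang and Zhou (2021) compared two types of stem cell transplantation with respect to leukemia relapse, which is truncated by non-relapse mortality. In such a study, underlying health may influence the choice of transplant, survival and relapse. It is not recorded exactly, but one could collect two noisy baseline assessments of it. We ask what such assessments can identify.

### 2.2 Estimands

Let $Z\in\{0,1\}$ be the treatment and $S(z)\in\{0,1\}$ the potential survival. Let $Y(z)$ be a bounded potential outcome, with $Y(z)=*$ when $S(z)=0$. Under consistency we observe $R=(Z,S,Y)$, together with proxies $V_1,V_2$. All statements are conditional on any measured covariates, which we omit.

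Write $G=\mathrm{LL}$ when $S(1)=S(0)=1$, and suppose that this event has positive probability. The survivor effects in the population, the treated and the controls are
$$
\Delta=E\{Y(1)-Y(0)\mid G=\mathrm{LL}\},
$$
$$
\Delta_{\mathrm T}=E\{Y(1)-Y(0)\mid G=\mathrm{LL},Z=1\},\qquad
\Delta_{\mathrm C}=E\{Y(1)-Y(0)\mid G=\mathrm{LL},Z=0\}.
$$
The identified set of an estimand consists of its values over all models that satisfy the stated assumptions and reproduce the law of $(V_1,V_2,R)$.

## 3 Identification

### 3.1 Identification of the latent conditional laws

Let $U$ be an unmeasured variable with law $\mu$ on a standard Borel space. Neither the space nor the law is known.

**Assumption 1 (Proxies).** Given $U$, the four blocks $V_1$, $V_2$, $Z$ and $(S(0),Y(0),S(1),Y(1))$ are mutually independent, and $0<e(U)=\operatorname{pr}(Z=1\mid U)<1$.

Define operators into $L^2(U)$ by
$$
Af=E\{f(V_1)\mid U\},\qquad Bg=E\{g(V_2)\mid U\},
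$$
with domains $L^2(V_1)$ and $L^2(V_2)$.

**Assumption 2 (Completeness).** For $j=1,2$ and $h\in L^2(U)$, $E\{h(U)\mid V_j\}=0$ implies $h=0$.

Equivalently, $A$ and $B$ have dense ranges. Two dense subspaces can be unrelated to each other. The next assumption implies completeness and also relates the two ranges.

**Assumption 3 (Linked proxies).** There are a bounded, injective, positive self-adjoint operator $\Lambda$ on $L^2(U)$ and numbers $\theta_1,\theta_2>0$ such that
$$
\operatorname{range}A=\operatorname{range}\Lambda^{\theta_1},\qquad
\operatorname{range}B=\operatorname{range}\Lambda^{\theta_2}.
$$

None of $\Lambda,\theta_1,\theta_2$ needs to be known. Conditions of this form are used to obtain convergence rates in inverse problems (Chen and Reiss, 2011). Here the condition serves for identification.

*Example 1.* Suppose that the proxies are complete and have the same conditional law given $U$, as with two independent runs of one assay. Take $\Lambda=(AA^*)^{1/2}$ and $\theta_1=\theta_2=1$. The measurement error is otherwise unrestricted.

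*Example 2.* If $U$ has finitely many values and both proxies are complete, take $\Lambda=I$.

*Example 3.* Let $U$ lie on a torus, with a density bounded above and away from zero. Let $V_j=U+\epsilon_j$, where the errors are independent of $U$ and have Fourier coefficients of modulus comparable to $(1+|k|)^{-\theta_j}$. The two ranges are Sobolev spaces of orders $\theta_1$ and $\theta_2$, so they belong to a common scale.

Let $\Pi_u$ be the conditional law of $R$ given $U=u$. For a bounded function $\varphi$, define the observable operators
$$
K_\varphi f=E\{f(V_1)\varphi(R)\mid V_2\},\qquad
Kf=E\{f(V_1)\mid V_2\},\qquad
Q_\lambda=(K^*K+\lambda I)^{-1}K^*.
$$

**Theorem 1.** *Suppose that $V_1,V_2,R$ are mutually independent given $U$ and that Assumption 3 holds. For all bounded $f,g,\varphi_1,\dots,\varphi_n$,*
$$
E\Big[f(V_1)g(V_2)\prod_{i=1}^nE\{\varphi_i(R)\mid U\}\Big]
=\lim_{\lambda\downarrow0}\big\langle g,\;K_{\varphi_1}Q_\lambda K_{\varphi_2}Q_\lambda\cdots Q_\lambda K_{\varphi_n}f\big\rangle_{L^2(V_2)}. \tag{1}
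$$
*Hence the joint law of $(V_1,V_2,\Pi_U)$ is identified. If $u\mapsto\Pi_u$ is injective, the law of $(U,V_1,V_2,R)$ is identified up to relabelling $U$.*

Moment recursions of this kind were used for finitely many latent classes by Mazaheri et al. (2025). Replicate measurements in finite mixtures were studied by Bonhomme et al. (2016) and Vandermeulen and Scott (2019). The new step is to control the regularized inverse in infinite dimensions.

**Remark 1.** Bridge functions (Miao et al., 2018) give another sufficient condition. Suppose that a subspace containing the constants has the following property: for every $f$ in it and every bounded $\varphi$, the equation $Kf'=K_\varphi f$ has a solution $f'$ in it. Completeness of $V_2$ gives $Af'=E\{\varphi(R)\mid U\}Af$. Iterating from $f=1$ and taking expectations identifies all moments of $\Pi_U$. Theorem 1 applies even when no such bridge exists.

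### 3.2 Sharp bounds on the survivor effects

Under Assumption 1, $\Pi_U$ determines $e=e(U)$, the survival probabilities $s_z=\operatorname{pr}\{S(z)=1\mid U\}$, and the distribution function $F_z$ of $Y(z)$ given $U$ and $S(z)=1$. For $0\le\pi\le s_z$, put
$$
\underline m_z(\pi)=s_z\int_0^{\pi/s_z}F_z^{-1}(t)\,dt,\qquad
\overline m_z(\pi)=s_z\int_{1-\pi/s_z}^1F_z^{-1}(t)\,dt,
$$
with both equal to zero if $s_z=0$. Let $\mathcal P$ be the set of measurable functions $\pi$ of $\Pi_U$ such that $E\pi>0$ and
$$
\max(0,s_0+s_1-1)\le\pi\le\min(s_0,s_1).
$$

**Theorem 2.** *Let $W=1$, $e$ or $1-e$ for $\Delta$, $\Delta_{\mathrm T}$ or $\Delta_{\mathrm C}$, respectively.*

*(a) Under Assumptions 1 and 3, the identified set is an interval with endpoints*
$$
\inf_{\pi\in\mathcal P}\frac{E[W\{\underline m_1(\pi)-\overline m_0(\pi)\}]}{E(W\pi)},\qquad
\sup_{\pi\in\mathcal P}\frac{E[W\{\overline m_1(\pi)-\underline m_0(\pi)\}]}{E(W\pi)}. \tag{2}
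$$
*It is a single point if $s_0,s_1\in\{0,1\}$ almost surely.*

*(b) Monotonicity, $S(1)\ge S(0)$, is compatible with the observed law if and only if $s_1\ge s_0$ almost surely. If it is imposed, the endpoints are given by (2) with $\pi=s_0$. They coincide if and only if, almost surely, $s_0\in\{0,s_1\}$ or $F_1$ is degenerate.*

These are the trimming bounds of Horowitz and Manski (1995) and Zhang and Rubin (2003), computed within levels of a variable that is never observed. The proxies therefore remove the confounding and also tighten the bounds. When $U$ determines the principal stratum, all three effects are point identified without monotonicity. Whether this is the case is itself determined by the observed law.

## 4 Completeness is not sufficient

### 4.1 Non-identification in ordinary measurement models

Let $U$ have a continuous positive density on a compact interval $\mathcal U$. Let $R$ take values in a finite set $\mathcal R$, with $d_r(u)=\operatorname{pr}(R=r\mid U=u)$. Suppose that $V_1,V_2,R$ are independent given $U$, and that $V_j$ has conditional density
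$$
p_j(v\mid u)=c_j(u)\,q_j(v)\,e^{uv},\qquad -1\le v\le1, \tag{3}
$$
where $q_j$ is a continuous positive density and $c_j$ is a normalizing factor. Truncated normal errors with any variance are an example. Both proxies are complete, by uniqueness of Laplace transforms. Write $\bar v_j(u)=E(V_j\mid U=u)$.

**Condition N.** If $H_r$, $r\in\mathcal R$, are entire functions of exponential type and $\sum_rd_rH_r=0$ almost everywhere on $\mathcal U$, then every $H_r$ is zero.

Condition N holds for a binary $R$ with a probit regression. For any $\mathcal R$, it holds on a uniformly dense set of continuous positive $d$. Both facts are proved in Supplementary Material C.1.

**Theorem 3.** *Suppose that Condition N holds, and let $0<\varepsilon<1$. There are $\delta>0$ and continuous functions $\psi_1,\dots,\psi_N$ with the following property. Let $d'(u)$ be any measurable probability vector on $\mathcal R$ such that, for every $r$,*
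$$
\int(d'_r-d_r)\,\bar v_1^{\,i}\,\bar v_2^{\,j}\,d\mu=0\quad(i,j\in\{0,1\}),\qquad
\Big|\int(d'_r-d_r)\psi_n\,d\mu\Big|\le\delta\quad(n\le N). \tag{4}
$$
*Then there are continuous conditional densities $p'_1,p'_2$ such that:*

*(a) the models $(\mu,d,p_1,p_2)$ and $(\mu,d',p'_1,p'_2)$ give exactly the same law of $(V_1,V_2,R)$;*

*(b) $|p'_j/p_j-1|\le\varepsilon$, and $p'_j(\cdot\mid u)$ has mean $\bar v_j(u)$ for every $u$;*

*(c) each $p'_j$ is complete: no nonzero finite signed measure $\nu$ satisfies $\int p'_j(v\mid u)\,\nu(du)=0$ for all $v$.*

The inequalities in (4) hold when $d'$ is uniformly close to $d$. They also hold when $d'$ is far from $d$ but oscillates rapidly around it.

### 4.2 The Hu–Schennach theorem

Theorem 1 of Hu and Schennach (2008) concerns a latent variable $X^*$, measurements $V_1,V_2$ and a response $R$, which may be discrete. In our notation, its assumptions are as follows.

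- (H1) The joint, marginal and conditional densities are bounded.
- (H2) $V_1,V_2,R$ are mutually independent given $X^*$.
- (H3) The integral operators with kernels $f_{V_1\mid X^*}$ and $f_{V_2\mid V_1}$ are injective, on integrable functions or on bounded integrable functions.
- (H4) Different values of $X^*$ give different conditional laws of $R$.
- (H5) A known functional, such as the mean, takes the value $x^*$ at $f_{V_1\mid X^*}(\cdot\mid x^*)$.

It concludes that the observed law determines $f_{R\mid X^*}$, $f_{V_1\mid X^*}$ and $f_{X^*\mid V_2}$ uniquely.

**Corollary 1.** *This conclusion is false. In model (3), let $R$ be binary with $d_1(u)=\Phi(u)$, the standard normal distribution function, and put $X^*=\bar v_1(U)$. There are infinitely many models with this observed law that satisfy (H1)–(H5), with the mean in (H5). They have the same law of $X^*$ and different smooth, strictly increasing regression functions $\operatorname{pr}(R=1\mid X^*)$.*

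**Remark 2.** The published argument considers the observable operator $K_\varphi K^{-1}$. This operator is similar to multiplication by $E\{\varphi(R)\mid U\}$, and the argument appeals to uniqueness of spectral decompositions. However, the similarity involves an unbounded inverse, and the operator need not be bounded or even closable. Lemma 1 below shows that in the probit example its graph is dense. The construction is related in spirit to complete biorthogonal systems that fail spectral synthesis (Markus, 1970). Theorem 1 restores the conclusion when Assumption 3 is added.

### 4.3 Consequences for survivor effects and for additional proxies

**Corollary 2.** *Let $Y$ be binary, so that $R=(Z,S,Y)$ has six values. Suppose that (3) holds and that $d$ is continuous, positive and satisfies Condition N. Under Assumptions 1 and 2, the identified set of $\Delta$ contains values arbitrarily close to $-1$ and to $1$.*

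If $q_1=q_2$, the same observed law also has a model satisfying Assumption 3, under which Theorem 2 applies. Thus the knowledge that two measurements are replicates has identifying power that completeness lacks.

One might hope to replace this knowledge by further proxies. That is not possible in general.

**Theorem 4.** *Let $U$ be uniform on $[0,1]$ and let $J\ge2$. Let $d,d'$ be measurable probability vectors on a finite set, each with linearly independent components, such that $\int d\,du=\int d'\,du$. There are two models, with response probabilities $d$ and $d'$, that give the same law of $(V_1,\dots,V_J,R)$. In each model the observed variables are mutually independent given $U$, and every $V_j$ is complete and has a positive, infinitely differentiable conditional density.*

## 5 Discussion

Two linked proxies identify the distribution of the confounder-specific laws of treatment, survival and outcome. This determines exactly what can be learned about survivor effects. Completeness alone, which plays the role of full rank in finite models, does not.

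The counterexample does not affect results for finitely many latent classes, or results that assume the bridge functions they use. Arguments that invoke the Hu–Schennach theorem for a continuous latent variable need to be checked again. Their conclusions may still hold because of additional structure, such as Assumption 3.

Some limitations remain. We use two proxies, whereas Deng, Chang and Zhou (2021) use one. Assumption 3 is sufficient, and we do not claim that it is necessary. Like completeness, it must be defended on substantive grounds. Finally, our results concern identification, and we have not studied estimation rates for the bounds in (2).

# Supplementary Material

## A Proofs of the identification theorems

### A.1 Proof of Theorem 1

We use two standard inequalities for bounded positive operators and $0<\theta<1$. The Löwner–Heinz inequality states that $H\le H'$ implies $H^\theta\le H'^\theta$. Hansen's (1980) inequality states that $J^*H^\theta J\le(J^*HJ)^\theta$ for a contraction $J$.

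Let $D_\varphi$ be multiplication by $E\{\varphi(R)\mid U\}$. Conditional independence gives $K_\varphi=B^*D_\varphi A$ and $K=B^*A$. We show that $T_\lambda=AQ_\lambda B^*$ converges strongly to the identity.

By Assumption 3 and the closed graph theorem, $J_1=\Lambda^{-\theta_1}A$ and $J_2=\Lambda^{-\theta_2}B$ are bounded and onto. Their adjoints are therefore bounded below. Since $K=J_2^*\Lambda^{\theta_1+\theta_2}J_1$,
$$
J_1^*\Lambda^{2(\theta_1+\theta_2)}J_1\le CK^*K,\qquad
J_2^*\Lambda^{2(\theta_1+\theta_2)}J_2\le CKK^*.
$$
Put $\theta=\theta_1/(\theta_1+\theta_2)$. After rescaling $J_1,J_2$ to contractions, the two inequalities give
$$
A^*A\le C'(K^*K)^\theta,\qquad B^*B\le C'(KK^*)^{1-\theta}.
$$
Hence $A=\hat A|K|^\theta$ and $B=\hat B|K^*|^{1-\theta}$ for some bounded $\hat A,\hat B$. With the polar decomposition $K=O|K|$,
$$
T_\lambda=\hat A\,|K|^2(|K|^2+\lambda I)^{-1}O^*\hat B^*.
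$$
Thus $\sup_\lambda\|T_\lambda\|\le\|\hat A\|\|\hat B\|$.

Next, $T_\lambda Af=A|K|^2(|K|^2+\lambda I)^{-1}f$. This converges to $Af$, because $A$ vanishes on $\ker K$. The range of $A$ is dense, so $T_\lambda\to I$ strongly.

The inner product in (1) equals
$$
\langle Bg,\;D_{\varphi_1}T_\lambda D_{\varphi_2}\cdots T_\lambda D_{\varphi_n}Af\rangle.
$$
Products of uniformly bounded, strongly convergent operators converge strongly. This proves (1).

Take a countable family of bounded $\varphi$ that determines probability laws. The variables $E\{\varphi(R)\mid U\}$ are bounded, so the mixed moments in (1) determine the law of $(V_1,V_2,\Pi_U)$. Given this triple, $R$ has law $\Pi_U$. If $u\mapsto\Pi_u$ is injective, it has a measurable inverse on its image, and $\Pi_U$ is a relabelling of $U$. ∎

### A.2 Proof of Theorem 2

Consider any compatible model. By Theorem 1, the law of $\Pi_U$, and hence (2), does not depend on the model. Put
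$$
\pi=\operatorname{pr}(G=\mathrm{LL}\mid\Pi_U),\qquad
m_z=E\{Y(z)1(G=\mathrm{LL})\mid\Pi_U\}.
$$
The Fréchet inequalities give $\pi\in\mathcal P$. The always-survivors contribute a submeasure of $s_z\,dF_z$ with mass $\pi$, so $\underline m_z(\pi)\le m_z\le\overline m_z(\pi)$. Since $e$ is a function of $\Pi_U$, Assumption 1 shows that the estimand equals $E\{W(m_1-m_0)\}/E(W\pi)$. It therefore lies between the endpoints (2).

Conversely, fix a compatible model and $\pi\in\mathcal P$. Keep the law of $(U,V_1,V_2,Z)$. Given $U$, draw $(S(1),S(0))$ equal to $(1,1),(1,0),(0,1),(0,0)$ with probabilities
$$
\pi,\qquad s_1-\pi,\qquad s_0-\pi,\qquad 1-s_0-s_1+\pi.
$$
Give the always-survivors the upper fraction $\pi/s_1$ of the quantiles of $F_1$ and the lower fraction $\pi/s_0$ of those of $F_0$. Give the remaining quantiles to the other survivors.

This preserves both assumptions and the observed law, and it attains the upper ratio in (2) at $\pi$. Reversing the two tails attains the lower ratio. Mixing these conditional laws of the potential outcomes attains all intermediate values.

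If $s_0,s_1\in\{0,1\}$, then $\pi=s_0s_1$ and $\underline m_z(\pi)=\overline m_z(\pi)$. This proves (a).

Monotonicity is equivalent to $\pi=s_0$, which is feasible exactly when $s_0\le s_1$. In that case $\underline m_0(s_0)=\overline m_0(s_0)$. Also, $\underline m_1(s_0)=\overline m_1(s_0)$ exactly when $s_0\in\{0,s_1\}$ or $F_1$ is degenerate. Since $W>0$, (b) follows. ∎

## B Proof of Theorem 3

In this section, integrals without a differential are over $\mu$, and $\|\cdot\|$ is the supremum norm. Put $I=\mathcal R\times\{0,1,2,\dots\}$.

We first build an alternative model that has the correct observed law. We then make it complete by changing one coefficient function at a time.

### B.1 Expansion of the observed law

Let $f_k$ and $g_k$ be the orthonormal polynomials of $q_1$ and $q_2$, with $f_0=g_0=1$. These densities are bounded below, so expansion in Legendre polynomials gives $\|f_k\|+\|g_k\|\le C(k+1)$.

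Set $\alpha_0=\alpha_1=1$ and $\alpha_k=\tau2^{-k}$ for $k\ge2$. Choose $\tau>0$ so that
$$
2\sum_{k\ge2}\alpha_k(\|f_k\|+\|g_k\|)\le\varepsilon c_*/2,\qquad
c_*=\min_{j,u,v}c_j(u)e^{uv}. \tag{5}
$$
Define
$$
a_k(u)=\alpha_k^{-1}E\{f_k(V_1)\mid U=u\},\qquad
b_k(u)=\alpha_k^{-1}E\{g_k(V_2)\mid U=u\}.
$$
Then $a_0=b_0=1$, and $a_1,b_1$ are affine functions of $\bar v_1,\bar v_2$.

The entire function $\zeta\mapsto\int f_k(v)e^{\zeta v}q_1(v)\,dv$ has a zero of order exactly $k$ at the origin. Orthogonality and Taylor's formula bound it by $|\zeta|^ke^{|\zeta|}/k!$. The same holds for $g_k$. Consequently $\sum_k(\|a_k\|+\|b_k\|)<\infty$, and
$$
p_1=q_1\sum_k\alpha_ka_kf_k,\qquad p_2=q_2\sum_k\alpha_kb_kg_k.
$$
The observed law is determined by the absolutely summable array
$$
M_r(k,l)=\int d_r\,a_k\,b_l.
$$

**Lemma 1.** *If $\gamma\in\ell^\infty(I)$ and $\sum_{r,l}\gamma_{r,l}d_rb_l=0$ almost everywhere, then $\gamma=0$. The vectors $\{M_r(k,l)\}_{(r,l)\in I}$, $k\ge0$, span a dense subspace of $\ell^1(I)$. Both statements also hold with the proxies interchanged.*

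*Proof.* We have $\sum_l\gamma_{r,l}b_l=c_2H_r$, where $H_r$ is entire and $|H_r(\zeta)|\le Ce^{3|\zeta|}$. Condition N gives $H_r=0$. If $l$ were the first index with $\gamma_{r,l}\ne0$, then $H_r$ would vanish to order exactly $l$ at the origin. Hence $\gamma=0$.

Now suppose that $\gamma\in\ell^\infty(I)$ annihilates all the stated vectors. The bounded function $\sum_{r,l}\gamma_{r,l}d_rb_l$ is orthogonal to every $a_k$, so it vanishes by completeness of $p_1$. Thus $\gamma=0$, and the Hahn–Banach theorem gives density. ∎

### B.2 An alternative model with the same observed law

Given $d'$, call a uniformly bounded sequence $x=(x_k)$ of continuous functions *free* if there are uniformly bounded continuous functions $w_{r,k}$ with
$$
\int w_{r,k}\,d'_{r'}\,x_{k'}=1\{(r,k)=(r',k')\}.
$$
We call these its dual functions. If they are bounded by $C_x$, then for every $\beta\in\ell^1(I)$ the continuous function $w=\sum\beta_{r,k}w_{r,k}$ satisfies
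$$
\int w\,d'_r\,x_k=\beta_{r,k}\quad\text{for all }(r,k),\qquad
\|w\|\le C_x\|\beta\|_1. \tag{6}
$$

Call a pair of free sequences $(x,y)$ *admissible* if:

1. $x_k=a_k$ and $y_k=b_k$ for $k=0,1$;
2. $\int d'_r\,x_k\,y_l=M_r(k,l)$ for all $r,k,l$;
3. $\sum_k\big(|\int t\,d'_rx_k|+|\int t\,d'_ry_k|\big)<\infty$ for every $r$ and every monomial $t$.

**Lemma 2.** *One can choose $\delta,\psi_1,\dots,\psi_N$ so that every $d'$ satisfying (4) has an admissible pair with $\|x_k-a_k\|\le2$ and $\|y_k-b_k\|\le2$ for all $k$.*

*Proof.* Constants $C$ depend only on the original model and on $\tau$. They do not depend on $d'$ or on the small number $\eta>0$ chosen below.

*Step 1: choice of the neighbourhood.* By Lemma 1, the functions $d_ra_k$ with $k\le1$ are linearly independent. Choose continuous functions $\omega_{r,k}$, $k\le1$, biorthogonal to them. Choose $\tilde\omega_{r,k}$ in the same way for the functions $d_rb_k$.

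Choose the inequalities in (4) so that they imply
$$
\sum_{r,k,l}\Big|\int(d'_r-d_r)a_kb_l\Big|\le\eta \tag{7}
$$
and
$$
\sum_{r,r'}\sum_{k,k'\le1}\Big\{\Big|\int(d'_{r'}-d_{r'})\omega_{r,k}a_{k'}\Big|+\Big|\int(d'_{r'}-d_{r'})\tilde\omega_{r,k}b_{k'}\Big|\Big\}\le\eta. \tag{8}
$$
Finitely many inequalities suffice, because $\sum_{k,l}\|a_k\|\|b_l\|<\infty$. Now fix $d'$ satisfying (4).

*Step 2: oscillating terms.* Let $\Psi$ be the finite collection of the functions $d'_r$ and their products with each $\omega$ and each $\tilde\omega$. Choose $\zeta_1,\zeta_2,\dots$ successively, of the form $\sqrt2\cos(nu)$, so that
$$
\sum_{\psi\in\Psi}\sum_i\Big\{\sum_k\Big(\Big|\int\psi\zeta_ia_k\Big|+\Big|\int\psi\zeta_ib_k\Big|\Big)
+\Big|\int\psi(\zeta_i^2-1)\Big|+\sum_{i'\ne i}\Big|\int\psi\zeta_i\zeta_{i'}\Big|\Big\}\le\eta. \tag{9}
$$
Also require $|\int u^nd'_r\zeta_i|\le2^{-i}$ for $n\le i$. This is possible by the Riemann–Lebesgue lemma, with dominated convergence for the sum over $k$.

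Split these functions into two disjoint sequences $(z_k)_{k\ge2}$ and $(\tilde z_k)_{k\ge2}$. Put $z_k=\tilde z_k=0$ for $k\le1$, and define
$$
X_k=a_k+z_k,\qquad Y_k=b_k+\tilde z_k.
$$

*Step 3: nearby sequences are free.* Let $x$ be any sequence of continuous functions with $\sum_k\|x_k-X_k\|\le\eta^{1/2}$. Put $v_{r,k}=\omega_{r,k}$ for $k\le1$ and $v_{r,k}=\omega_{r,0}z_k$ for $k\ge2$. Define matrices indexed by $I$:
$$
\Gamma_{(r,k),(r',k')}=\int v_{r,k}\,d'_{r'}\,x_{k'},\qquad
\Gamma^0_{(r,k),(r',k')}=1(k\le1,\ k'\ge2)\int\omega_{r,k}\,d'_{r'}\,a_{k'}.
$$
Use the Banach algebra norm given by the supremum of absolute row sums. Then $\Gamma^0$ has norm at most $C$, and $(\Gamma^0)^2=0$.

By (8), (9) and $a_0=1$, the matrix $\Gamma-\mathrm{Id}-\Gamma^0$ has norm at most $C\eta^{1/2}$. The inverse of $\mathrm{Id}+\Gamma^0$ is $\mathrm{Id}-\Gamma^0$. Hence, for small $\eta$, a Neumann series shows that $\Gamma^{-1}$ exists and has norm at most $C$.

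The functions $w_i=\sum_{j\in I}(\Gamma^{-1})_{ij}v_j$, $i\in I$, are dual to $x$ and bounded by $C$. The same argument applies to sequences near $Y$.

*Step 4: exact matching.* Put
$$
\mathcal E_r(k,l)=M_r(k,l)-\int d'_rX_kY_l.
$$
By (7) and (9), $\sum|\mathcal E_r(k,l)|\le2\eta$. By the equalities in (4), $\mathcal E_r(k,l)=0$ when $k,l\le1$.

For each $l$, solve the finite system
$$
\int d'_r\,a_k\,\rho_l=\mathcal E_r(k,l),\qquad r\in\mathcal R,\ k\le1,
$$
with $\rho_l$ in the span of the $\omega_{r,k}$. By (8), its matrix is close to the identity. Thus $\rho_0=\rho_1=0$, and the coefficients of all the $\rho_l$ have total absolute sum at most $C\eta$.

Set $y_l=Y_l+\rho_l$. Property 2 now holds for $X_0,X_1$ and all $y_l$. Step 3 shows that $y$ is free, with dual functions bounded by $C$.

By (9), $\sum_k|\int d'_rX_k\omega|\le C$ for each of the functions $\omega$. The remaining errors
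$$
\mathcal E'_r(k,l)=M_r(k,l)-\int d'_rX_ky_l
$$
therefore have total absolute sum at most $C\eta$. For each $k\ge2$, apply (6) to $y$ and add to $X_k$ a function that removes these errors. Call the result $x_k$, and put $x_k=a_k$ for $k\le1$.

Property 2 now holds throughout, and $\sum_k\|x_k-X_k\|\le C\eta$. Step 3 shows that $x$ is free. Property 3 follows from the last requirement in Step 2 and from summability of $\|a_k\|$, $\|b_k\|$ and the corrections. Finally, choose $\eta$ small enough that the preceding steps apply and $\sqrt2+C\eta\le2$. ∎

### B.3 Making the alternative model complete

**Lemma 3.** *Let $(x,y)$ be admissible, let $t$ be a monomial, and let $\kappa>0$. For every sufficiently large $j$, one can replace $x_j$ by a function $x_j^*$ so that the pair remains admissible,*
$$
\alpha_j\|f_j\|\,\|x_j^*-x_j\|\le\kappa,
$$
*and $t$ is within $\kappa$, in supremum norm, of the span of $x_0,\dots,x_{j-1},x_j^*$. The symmetric statement holds for $y$.*

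*Proof.* Write $\mathcal Lw=\big(\int w\,d'_r\,y_l\big)_{(r,l)\in I}$, and let $C_y$ bound the dual functions of $y$. Property 3 gives $\mathcal Lt\in\ell^1(I)$. By property 2 and Lemma 1, there is a finite linear combination $\xi$ of the $x_k$ with
$$
\|\mathcal L(t-\xi)\|_1\le\kappa/(4C_y).
$$
Take $j\ge2$ larger than all indices in $\xi$, and so large that $\|\mathcal Lx_j\|_1\le\kappa/(4C_y)$. This is possible because $M$ is summable.

By (6), there is a continuous $w$ with $\|w\|\le\kappa/2$ and $\mathcal Lw=\mathcal Lx_j-\mathcal L(t-\xi)$. Put
$$
x^\circ=t-\xi+w.
$$
Then $\mathcal Lx^\circ=\mathcal Lx_j$, and $\|x^\circ-x_j\|$ is bounded independently of $j$. Since $\alpha_j\|f_j\|\to0$, we have $\alpha_j\|f_j\|\|x^\circ-x_j\|\le\kappa$ for large $j$.

Set $x_j^*=x^\circ+s(x_j-x^\circ)$ with $0<s<1$. Properties 1–3 hold for every such $s$. If $s$ is small, then $\|\xi+x_j^*-t\|\le\kappa$.

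It remains to preserve freeness. Let $w_{r,k}$ be the dual functions of $x$, and consider the finite matrix
$$
\Theta_{rr'}(s)=\int w_{r,j}\,d'_{r'}\,x_j^*.
$$
Its determinant is a polynomial in $s$ that equals one at $s=1$. We may therefore choose a small $s$ at which $\Theta$ is invertible. Define
$$
w^*_{r,j}=\sum_{r'}(\Theta^{-1})_{rr'}w_{r',j},\qquad
w^*_{r,k}=w_{r,k}-\sum_{r'}\Big(\int w_{r,k}\,d'_{r'}\,x_j^*\Big)w^*_{r',j}\quad(k\ne j).
$$
These functions are uniformly bounded and dual to the new sequence. ∎

### B.4 Conclusion

Start from the pair in Lemma 2. Apply Lemma 3 alternately to $x$ and $y$, using every monomial infinitely often for each. Choose tolerances with $\sum_i\kappa_i\le\varepsilon c_*/2$, and at each stage choose an index larger than all earlier ones.

Each coordinate changes at most once, and the coordinates used in an approximation never change afterwards. The limiting sequences therefore satisfy properties 1 and 2. The uniformly closed span of each contains every polynomial.

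Define
$$
p'_1=q_1\sum_k\alpha_kx_kf_k,\qquad p'_2=q_2\sum_k\alpha_ky_kg_k.
$$
By (5) and the choice of tolerances, the series converge absolutely and uniformly, and $|p'_j-p_j|\le\varepsilon c_*q_j\le\varepsilon p_j$. The coefficients of degrees zero and one are unchanged. Hence $p'_j$ is a continuous conditional density with mean $\bar v_j$, which proves (b).

The joint density of $(V_1,V_2,R)$ in the new model is
$$
q_1(v_1)q_2(v_2)\sum_{k,l}\alpha_k\alpha_l\,f_k(v_1)g_l(v_2)\int d'_r\,x_k\,y_l.
$$
Property 2 gives (a).

If $\int p'_1(v\mid u)\,\nu(du)=0$ for all $v$, integration against $f_k$ gives $\int x_k\,d\nu=0$ for all $k$. Thus $\nu$ annihilates every polynomial, so $\nu=0$. The same holds for $p'_2$, which proves (c). ∎

## C Remaining proofs

### C.1 Examples of Condition N

Suppose that $(1-\Phi)H_0+\Phi H_1=0$ on an interval. Then $\Phi(H_0-H_1)=H_0$ on the complex plane. If $H_0\ne H_1$, the entire function $\Phi$ is a quotient of entire functions of order at most one. By Hadamard factorization it then has order at most one. But $\Phi'(\zeta)=(2\pi)^{-1/2}e^{-\zeta^2/2}$ has order two. Hence $H_0=H_1$, and both are zero.

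For a general $\mathcal R$, single out a category $0$. For $r\ne0$, let $d_r$ be a polynomial plus a nonzero multiple of $|u-u_r|$, where the $u_r$ are distinct interior points. Put $d_0=1-\sum_{r\ne0}d_r$. Positive vectors of this form are uniformly dense among continuous positive probability vectors.

A relation as in Condition N reads $H_0+\sum_{r\ne0}(H_r-H_0)d_r=0$. It makes $(H_r-H_0)|u-u_r|$ analytic near $u_r$, which forces $H_r=H_0$. Then $H_0=0$. ∎

### C.2 Proof of Corollary 1

Choose a nonzero polynomial $\chi$ orthogonal in $L^2(\mu)$ to $1,\bar v_1,\bar v_2,\bar v_1\bar v_2$. For every sufficiently small $s$, the function $d'_1=\Phi+s\chi$ is strictly increasing and takes values in $(0,1)$. With $d'_0=1-d'_1$, it satisfies (4). Apply Theorem 3.

The derivative of $\bar v_1$ is $\operatorname{var}(V_1\mid U=u)>0$, so $X^*=\bar v_1(U)$ is a smooth reparametrization. All densities are continuous and positive on compact sets, which gives (H1). Condition (H2) holds by construction, (H4) holds because $d'_1$ is strictly increasing, and (H5) holds by Theorem 3(b).

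The first part of (H3) follows from Theorem 3(c). The second concerns only the observed law, so it can be checked in model (3). Suppose that $h$ is integrable and $\int f_{V_2\mid V_1}(\cdot\mid v)h(v)\,dv=0$. Completeness of $p_2$ gives
$$
\int e^{uv}\,q_1(v)\,\frac{h(v)}{f_{V_1}(v)}\,dv=0\qquad(u\in\mathcal U).
$$
Uniqueness of Laplace transforms gives $h=0$. ∎

### C.3 Proof of Corollary 2

Let $r_*$ be the category $(Z,S,Y)=(1,1,1)$, and let $\gamma>0$ be small. For each category $r$, choose a strictly positive probability vector $d^{(r)}$ with mass at least $1-\gamma$ on $r$. Conditional on the treatment opposite to that of $r$, let it put probability at least $1-\gamma$ on death if $r\ne r_*$, and on $(S,Y)=(1,0)$ if $r=r_*$.

For small $\gamma$ we can write $d(u)=\sum_r\lambda_r(u)d^{(r)}$, with continuous positive weights that sum to one. These weights converge uniformly to $d_r$ as $\gamma\to0$.

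Divide $\mathcal U$ into $n$ equal intervals. Divide each interval $\mathcal I$ into six pieces of $\mu$-measures $\int_{\mathcal I}\lambda_r\,d\mu$, and let $d^n=d^{(r)}$ on the piece labelled $r$. Then $\int(d^n-d)\psi\,d\mu\to0$ for every continuous $\psi$.

Subtract from each $d^n_r$ the $L^2(\mu)$ projection of $d^n_r-d_r$ on the span of $1,\bar v_1,\bar v_2,\bar v_1\bar v_2$. These corrections sum to zero over $r$ and tend uniformly to zero. For large $n$, the result $d'$ is a positive probability vector satisfying (4).

Apply Theorem 3. Given $U$, draw $Z$, $(S(0),Y(0))$ and $(S(1),Y(1))$ independently, with the laws specified by $d'$. This model satisfies Assumptions 1 and 2 and has the given observed law.

Let $n\to\infty$ and then $\gamma\to0$. Both $\operatorname{pr}(G=\mathrm{LL})$ and $\operatorname{pr}\{G=\mathrm{LL},\,Y(1)-Y(0)=1\}$ converge to $\operatorname{pr}(R=r_*)>0$. Hence $\Delta\to1$. Interchanging the two outcome values gives $\Delta\to-1$. ∎

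### C.4 Proof of Theorem 4

We need the following fact. Let $\mathcal F$ be a finite linearly independent family of bounded functions on $[0,1]$, let $\{\psi_i\}$ be a subfamily, and let $x^\circ$ be smooth. Then there is a smooth $z$, orthogonal to every $\psi_i$, such that
$$
\mathcal F\cup\{(x^\circ+sz)\psi_i\}_i
$$
is linearly independent for all but finitely many $s$.

To prove it, correct $\sqrt2\cos(nu)$ by a polynomial that tends uniformly to zero, so that the result $z_n$ is orthogonal to all the $\psi_i$. The Gram matrix of $\mathcal F\cup\{z_n\psi_i\}$ converges to a nonsingular block diagonal matrix. Take $z=z_n$ for a large $n$. The Gram determinant of the displayed family is then a polynomial in $s$ with nonzero leading coefficient, which proves the fact.

For each $j\le J$, we build two lists of smooth functions, $(x^j_k)$ and $(\tilde x^j_k)$, starting with $x^j_0=\tilde x^j_0=1$. At each stage we maintain two properties:

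- the products $d_r\prod_jx^j_{k_j}$ are linearly independent, and so are the products $d'_r\prod_j\tilde x^j_{k_j}$;
- corresponding products have equal integrals.

Both hold initially, by hypothesis.

To extend the lists for proxy $j$, let $\psi_i$ and $\tilde\psi_i$ be the current products with $k_j=0$. Given a monomial $t$, the fact provides a smooth $x$ arbitrarily close to $t$ that preserves independence in the first model. Since the $\tilde\psi_i$ are independent, some polynomial $\tilde x^\circ$ satisfies $\int\tilde x^\circ\tilde\psi_i=\int x\psi_i$ for all $i$. The fact then gives $\tilde x=\tilde x^\circ+sz$, which satisfies the same equations and preserves independence in the second model. Append $x$ and $\tilde x$.

Repeat this step for every proxy, both models and every monomial, with accuracy tending to zero. Each list then has dense span in $C[0,1]$. Define, for $v\in[0,1]$,
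$$
p_j(v\mid u)=1+\sum_{k\ge1}\epsilon_{jk}\,x^j_k(u)\cos(\pi kv),\qquad
p'_j(v\mid u)=1+\sum_{k\ge1}\epsilon_{jk}\,\tilde x^j_k(u)\cos(\pi kv).
$$
Choose $\epsilon_{jk}>0$ so small that both series converge absolutely with all derivatives and are bounded by $1/2$. These are positive smooth conditional densities. The observed laws agree coefficient by coefficient. Completeness follows from density of the spans, as in B.4. ∎
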